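\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{^{\top}}

\title{The Tractability Frontier of Polymatrix Games\\ with Prescribed Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A polymatrix game has a player at each vertex of a graph and a two-player game on each edge. Its Nash equilibria can be computed or approximated efficiently when the edge games are all zero-sum, all potential games, or all supermodular. The unrestricted problem is PPAD-complete. We determine the complexity of approximation for \emph{every} prescribed finite set $\Gamma$ of edge games on a common action set, when the graph, the edge weights and the players' private payoffs form the input.

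The three classical cases are essentially the only tractable ones. We give three explicit conditions on the payoff matrices, which extend those cases to certain degenerate and rank-one games. If $\Gamma$ meets one of them, there is a fully polynomial-time approximation scheme. Otherwise the problem is PPAD-complete.

Hardness persists at constant error on graphs of bounded degree. This strengthening is unconditional, except for one rank-one family for which we assume the PCP-for-PPAD conjecture. For example, rock--paper--scissors on a network is solvable in polynomial time if a win and a loss have equal size, and is PPAD-complete to approximate for every other ratio.
\end{abstract}

\tableofcontents

\section{Introduction}

Polymatrix games are a standard model of strategic interaction on a network. Each player chooses one strategy, uses it against all her neighbors, and receives the sum of her payoffs. Finding an approximate Nash equilibrium is PPAD-complete~\cite{dgp}, even at constant error with two actions and bounded degree~\cite{rub,pure}.

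Three restrictions on the edge games are known to help. Zero-sum edges lead to a linear program~\cite{dp09,cd,ccdp}. Coordination edges give a potential function, and hence an approximation scheme~\cite{ms,cd}. Supermodular edges make best responses monotone~\cite{topkis}. Cai and Daskalakis~\cite{cd} showed that two natural extensions are PPAD-complete: mixing zero-sum with coordination edges, and allowing all strictly competitive games.

These results concern particular classes, and the hardness proofs are free to choose edge games that suit the reduction. In a model of a network, the interaction is usually given. What varies is who meets whom, how often, and what each player privately prefers. This raises the classification problem behind the results above: \emph{which sets of edge games are tractable?} Chen, Paparas and Yannakakis~\cite{cpy} asked for such a dichotomy for exchange markets. To our knowledge, none was known for equilibria of polymatrix games, even with two actions. We give one for every number of actions.

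\subsection{Our results}

Fix the action set $[q]$. A \emph{game} is a pair $(A,B)$ of rational $q\times q$ matrices. When its players choose $s$ and $t$, they receive $A(s,t)$ and $B(t,s)$. A \emph{language} $\Gamma$ is a finite set of games that contains $(B,A)$ whenever it contains $(A,B)$. A \emph{$\Gamma$-network} is a simple graph with a positively weighted game from $\Gamma$ on each edge, and an arbitrary vector of private payoffs at each vertex. The problem $\textsc{Nash}(\Gamma)$ asks for an $\eps$-equilibrium of a normalized $\Gamma$-network, with $1/\eps$ given in unary; see Definition~\ref{def:eq}.

\paragraph{The dichotomy.}
Only second differences of the matrices matter. A \emph{pair} is a vector $e=\one_s-\one_t$ with $s\ne t$; it represents a switch from $t$ to $s$. The number $f\T Ae$ is the effect of an opponent's switch $e$ on a player's gain from her own switch $f$. Write $A\simeq A'$ if these numbers agree for all pairs $e,f$.

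A pair $f$ is \emph{responsive} if $f\T Ae\ne0$ for some matrix $A$ occurring in $\Gamma$ and some pair $e$. It is \emph{influential} if some $e\T Af$ is nonzero, and \emph{active} if it is both. Vectors $a,b\in\R^q$ are \emph{comonotone} if $(a\T e)(b\T e)\ge0$ for every pair $e$.

\begin{definition}\label{def:classes}
For $\sigma\in\{1,-1\}$, consider the following conditions.
\begin{enumerate}[label=(\roman*)]
\item Every game in $\Gamma$ satisfies $A\simeq\sigma B\T$.
\item There are rational comonotone vectors $a,b$ such that every game in $\Gamma$ satisfies $A\simeq\sigma B\simeq c\,ab\T$, with a rational $c$ depending on the game.
\end{enumerate}
The language is \emph{cooperative} if (i) or (ii) holds with $\sigma=1$, and \emph{competitive} if (i) or (ii) holds with $\sigma=-1$. It is \emph{ordered} if, for each active pair $e$, one of $e,-e$ can be declared \emph{upward} so that $f\T Ae\ge0$ for all upward $e,f$ and all matrices $A$ in $\Gamma$.
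\end{definition}

Condition (i) describes potential games and, up to strategically irrelevant terms, zero-sum games. Games that are supermodular in a common order form an ordered language.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a language.
\begin{enumerate}
\item If $\Gamma$ is ordered or competitive, an exact equilibrium of a $\Gamma$-network can be computed in polynomial time.
\item If $\Gamma$ is cooperative, a pure $\eps$-equilibrium can be computed in time polynomial in the input length and $1/\eps$.
\item In every other case, $\textsc{Nash}(\Gamma)$ is PPAD-complete.
\end{enumerate}
\end{theorem}

\paragraph{Constant error.}
Call $\Gamma$ a \emph{two-team language} if there are rational $a,b$ such that every game satisfies $A\simeq B\simeq c\,ab\T$, some $c$ is nonzero, and $(a\T e)(b\T e)$ takes both signs over pairs $e$. An example is the single game $A=B=ab\T$ with $a=(0,1,2)$ and $b=(0,2,1)$.

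\begin{theorem}\label{thm:constant}
Suppose $\Gamma$ is not ordered, competitive or cooperative. If it is not a two-team language, then $\textsc{Nash}(\Gamma)$ is PPAD-hard for some fixed $\eps>0$ on graphs of some fixed maximum degree. If it is a two-team language, the same holds assuming PCP for PPAD.
\end{theorem}

A proof of the PCP-for-PPAD conjecture has been announced~\cite{openai}. We keep it as a hypothesis, and use it only for the last sentence of Theorem~\ref{thm:constant}.

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item Let $q=2$, and represent each game by $(\alpha,\beta)=(e\T Ae,e\T Be)$ with $e=\one_1-\one_2$. There is an approximation scheme if all games have $\alpha=\beta$, or all have $\alpha=-\beta$, or all have $\alpha,\beta\ge0$. Otherwise constant-error approximation is PPAD-complete.
\item Let $\Gamma$ consist of rock--paper--scissors, with payoff $w>0$ for a win, $-l<0$ for a loss and zero for a tie. An exact equilibrium is computable in polynomial time if $w=l$. Otherwise constant-error approximation is PPAD-complete.
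\end{enumerate}
\end{corollary}

Table~\ref{tab} collects the cases.

\begin{table}[ht]
\centering
\caption{The complexity of equilibria in $\Gamma$-networks.}\label{tab}
\smallskip
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Language}&\textbf{Complexity and accuracy}&\textbf{Proof}\\\hline
Ordered or competitive&Polynomial, exact&Section~\ref{sec:alg}\\\hline
Cooperative&Fully polynomial approximation scheme&Section~\ref{sec:alg}\\\hline
Two-team&PPAD-complete, inverse-polynomial error&Section~\ref{sec:team}\\\hline
Two-team&PPAD-complete, constant error under PCP for PPAD&Section~\ref{sec:team}\\\hline
All others&PPAD-complete, constant error&Section~\ref{sec:links}\\\hline
\end{tabular}
\end{table}

\subsection{Technical overview}

Our starting point is the proof by Panageas, Shein, Taherijam and Vazirani~\cite{pstv} that Hylland--Zeckhauser markets are hard with three prescribed utility values. Since they cannot tune utilities, they put the one available comparison in series with itself, obtaining a price ratio that the utilities do not offer. Their wires also disturb the variables they read, and they cancel that disturbance by calibrating supplies. We face the same two obstacles, and use both remedies with edge weights in place of supplies.

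\paragraph{Walks of games.}
Private payoffs can confine a player to two actions. An edge between two such players has a forward coefficient $\alpha$ and a backward coefficient $\beta$. A circuit needs edges with $\beta=0$, which $\Gamma$ need not provide. We therefore compose edges along closed walks in a finite graph whose vertices are the active pairs. The ratio $\alpha/\beta$ multiplies along a walk.

\paragraph{Amplification and cancellation.}
If some closed walk has $|\alpha|>|\beta|$, repeating it makes the backward effect negligible, however close the original ratio is to one. A closed walk with $\alpha<0$ then provides negation, and one exists unless $\Gamma$ is ordered. If every ratio is $1$ or $-1$, repetition gains nothing. In that case we connect a walk of each ratio in parallel, with weights that make their backward effects cancel. Both walks also feed each endpoint back to itself. We remove this feedback with two kinds of edges, which are both available unless $\Gamma$ is cooperative or competitive.

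\paragraph{Rigidity.}
The conditions found by these tests concern only two-action restrictions. A geometric argument makes them global. Each action determines two points, one describing its response and one its influence. The conditions force all corresponding difference vectors to be parallel. The two configurations are then homothetic or collinear, which explains cases (i) and (ii) of Definition~\ref{def:classes}. It also shows that only two-team languages remain.

\paragraph{Two teams.}
In a two-team language every closed walk has ratio one, so neither remedy applies. Here we use an idea of Bernasconi and Castiglioni~\cite{bc}: place copies of a hard instance inside each gate, with enough different offsets that some of them absorb any backward effect. We spread the gate's signals over an expander. The degree and the accuracy then depend only on the fraction of constraints that a solution may violate.

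\subsection{Related work}

Our model follows the conservative dichotomies for constraint satisfaction~\cite{kz}, in which the language is fixed and unary terms are free. Deligkas, Eiben, Gutin, Neary and Yeo~\cite{degny} classified two-action polymatrix games for a different task, maximizing welfare or potential. Papadimitriou and Peng~\cite{pp} studied public goods games on directed networks, where influence is one-way by definition.

The algorithms in Section~\ref{sec:alg} are classical~\cite{topkis,ms,dp09,cd}, with small extensions. The change of variables for rank-one games is in the spirit of the pseudo-potentials of Dubey, Haimanko and Zapechelnyuk~\cite{dhz}. Adding a coordination game to a zero-sum game to get one-way influence is the idea behind the hardness of their mixture in~\cite{cd}. Our contribution is that the list of tractable languages is complete.

Hollender, Maystre and Nagarajan~\cite{hmn} proved CLS-hardness for two-team polymatrix games. Bernasconi and Castiglioni~\cite{bc} proved PPAD-hardness of min-max optimization over a product domain. An extension to quadratic objectives and two-team polymatrix games, at inverse-polynomial error, has also been announced~\cite{bcch}. We claim no novelty for that statement. Section~\ref{sec:team} adapts the method of~\cite{bc} to a prescribed game, bounded degree and constant error. Its proof does not rely on either paper.

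\paragraph{Organization and notation.}
Section~\ref{sec:prelim} sets up the model. Section~\ref{sec:structure} divides the remaining languages into three cases, which Sections~\ref{sec:links} and~\ref{sec:team} prove hard. Section~\ref{sec:alg} gives the algorithms. Throughout, $\Gamma$ is fixed and implicit constants may depend on it. We write $V\subset\R^q$ for the span of the pairs. A vector is orthogonal to $V$ exactly when it is constant.

\section{Preliminaries}\label{sec:prelim}

\subsection{The source problem: Pure-Circuit}

An instance of Pure-Circuit has nodes $[m]$, each of which is the output of exactly one gate. The three nodes of a gate are distinct. A solution assigns $0$, $1$ or $\bot$ to each node, subject to the following rules.
\begin{itemize}
\item A NOR gate outputs $1$ if both inputs are $0$, and outputs $0$ if some input is $1$.
\item A PURIFY gate has one input and two outputs. At least one output is Boolean, and both equal the input if the input is Boolean.
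\end{itemize}
Finding a solution is PPAD-complete~\cite{pure}. We may assume that each node is an input of at most one gate, by distributing its value through a tree of PURIFY gates.

The PCP-for-PPAD conjecture of~\cite{bpr}, in its polynomial-time form, is equivalent to the following statement~\cite[Theorem~2.2]{pcp}. For some constant $\rho_0>0$, it is PPAD-hard to satisfy all but a $\rho_0$ fraction of the gates, even when every node is an input exactly once. That theorem uses NAND gates; exchanging $0$ and $1$ gives the NOR version, as in~\cite[Section~5.1]{pstv}.

We attach an affine function to every node. For a NOR gate with inputs $u,v$ and output $w$, put $F_w(z)=\frac12-z_u-z_v$. For a PURIFY gate with input $u$ and outputs $v,w$, put $F_v(z)=z_u-\frac13$ and $F_w(z)=z_u-\frac23$. Let $J_{wu}$ be the coefficient of $z_u$ in $F_w$. Every row and column of $J$ has at most two nonzero entries, each equal to $\pm1$. Also $|F_w|\le\frac32$ on $[0,1]^m$.

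\begin{definition}
A vector $z\in\R_{\ge0}^m$ \emph{satisfies} node $v$ if
\[
 F_v(z)>\tfrac1{10}\ \Longrightarrow\ z_v\ge\tfrac9{10},
 \qquad
 F_v(z)<-\tfrac1{10}\ \Longrightarrow\ z_v\le\tfrac1{10}.
\]
It is a \emph{$\rho$-solution} if it satisfies all but at most $\rho m$ nodes.
\end{definition}

\begin{lemma}\label{lem:source}
Finding a $0$-solution is PPAD-hard. Assuming PCP for PPAD, so is finding a $\rho$-solution for some constant $\rho>0$.
\end{lemma}
\begin{proof}
Read $z_v\le\frac1{10}$ as $0$, $z_v\ge\frac9{10}$ as $1$, and other values as $\bot$. Consider a gate whose outputs are satisfied. If its inputs prescribe a Boolean output, the corresponding function has the right sign and absolute value at least $\frac7{30}$. For a PURIFY gate, one of the two functions always has absolute value at least $\frac16$. So the gate holds. There are at least $m/2$ gates, so we can take $\rho=\rho_0/2$.
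\end{proof}

\subsection{Networks and binary players}

A $\Gamma$-network specifies a rational weight $w_{uv}>0$ and a game $(A_{uv},A_{vu})\in\Gamma$ for each edge $uv$, and a vector $\theta_v\in\mathbb Q^q$ for each player $v$. At a mixed profile $p$, the payoffs of $v$'s actions form the vector
\[
 \pi_v(p)=\theta_v+\sum_{u\sim v}w_{uv}A_{vu}p_u.
\]

\begin{definition}\label{def:eq}
A network is \emph{normalized} if $\|\theta_v\|_\infty+\sum_uw_{uv}\le1$ for all $v$. A profile is an \emph{$\eps$-equilibrium} if every action played with positive probability is within $\eps$ of a best response.
\end{definition}

This is the well-supported notion, and finding such a profile is in PPAD~\cite{dgp}. Our hardness results also hold for expected regret at most $\eps$. Indeed, moving the probability of all actions with loss above $\sqrt\eps$ to a best response gives an $O(\sqrt\eps)$-equilibrium in our sense. In reductions we normalize last, by dividing all weights, private payoffs and $\eps$ by one number.

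If $A\simeq A'$, then $A-A'=y\one\T+\one z\T$ for some $y,z$. We may thus replace $A$ by $A'$ and adjust the private payoffs without changing any difference between a player's payoffs.

A player has \emph{sort} $e=\one_s-\one_t$ if her private payoffs rule out all actions other than $s,t$. A penalty proportional to her total weight suffices. Let $x_v$ be her probability of $s$, and call $g_v=e\T\pi_v$ her \emph{advantage}. In an $\eps$-equilibrium,
\begin{equation}\label{eq:binary}
 g_v>\eps\ \Longrightarrow\ x_v=1,\qquad g_v<-\eps\ \Longrightarrow\ x_v=0.
\end{equation}
The advantage is affine in her neighbors' variables. Private payoffs let us choose its constant term freely.

\subsection{Arcs and walks}

An \emph{arc} from an active pair $e$ to an active pair $f$ is a game $(A,B)\in\Gamma$ with $f\T Ae\ne0$. Its \emph{coefficients} are
\[
 \alpha=f\T Ae,\qquad\beta=e\T Bf.
\]
Placing this game with weight $w$ between a player $u$ of sort $e$ and a player $v$ of sort $f$ adds $w\alpha x_u$ to $g_v$ and $w\beta x_v$ to $g_u$. If $\beta\ne0$, the game $(B,A)$ is the \emph{reverse} arc, with the coefficients exchanged. For a walk $W$, let $\alpha(W)$ and $\beta(W)$ be the products of the respective coefficients.

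Let $Y$ be the span of the vectors $Ae$, and $Z$ the span of the vectors $A\T e$, over all matrices $A$ in $\Gamma$ and all pairs $e$. A pair is responsive exactly when it is not orthogonal to $Y$, and influential exactly when it is not orthogonal to $Z$. If every matrix satisfies $A\simeq0$, each player has a dominant action and $\Gamma$ is ordered. We exclude this case from now on. Then both $Y$ and $Z$ contain nonconstant vectors.

\begin{lemma}\label{lem:active}
Active pairs exist, and a vector of $Y$ or $Z$ orthogonal to all of them is constant. For all active $e,f$ there is a walk of two arcs from $e$ to $f$.
\end{lemma}
\begin{proof}
For any nonconstant $y,z\in\R^q$, some pair is orthogonal to neither. To see this, take $s,t$ with $y_s\ne y_t$. If $z_s=z_t$, take $r$ with $z_r\ne z_s$ and pair it with whichever of $s,t$ differs from it in $y$. When $y\in Y$ and $z\in Z$, the resulting pair is active. This proves the first sentence. For the second, choose nonconstant vectors of the form $y=Ae$ and $z=A'^{\top}f$.
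\end{proof}

\section{The structure of a language}\label{sec:structure}

\begin{proposition}\label{prop:cases}
If $\Gamma$ is not ordered, competitive or cooperative, then one of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item Some closed walk has $|\alpha(W)|>|\beta(W)|$, and some closed walk has $\alpha(W)<0$.
\item Every arc has $\beta\ne0$, both signs of $\alpha\beta$ occur among the arcs, and some closed walk has $\alpha(W)=-\beta(W)$.
\item $\Gamma$ is a two-team language.
\end{enumerate}
\end{proposition}

We first pass from conditions on pairs to conditions on whole matrices.

\begin{lemma}[Rigidity]\label{lem:rigid}
Suppose that $\sigma\in\{1,-1\}$ and nonzero reals $\omega_e$ satisfy
\begin{equation}\label{eq:weights}
 \omega_f\,f\T Ae=\sigma\,\omega_e\,e\T Bf
\end{equation}
for all active $e,f$ and all $(A,B)\in\Gamma$. Then one of the following holds.
\begin{enumerate}[label=(\roman*)]
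\item All $\omega_e$ are equal, and every game has $A\simeq\sigma B\T$.
\item There are rational $a,b$ such that every game has $A\simeq\sigma B\simeq c\,ab\T$. The active pairs are those with $(a\T e)(b\T e)\ne0$, and $\omega_e$ is a fixed multiple of $b\T e/a\T e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define two linear maps on $V$, with a coordinate for each game $(A,B)$ and active pair $e$:
\[
 \ell(f)=(f\T Ae),\qquad r(f)=(\sigma\omega_e\,e\T Bf).
\]
By Lemma~\ref{lem:active}, $\ell(f)=0$ exactly when $f\perp Y$, and $r(f)=0$ exactly when $f\perp Z$. Put $\omega_f=0$ for pairs that are responsive but not influential. Then $r(f)=\omega_f\ell(f)$ for every pair with $\ell(f)\ne0$.

Place action $s$ at the point $\ell(\one_s-\one_1)$. Suppose that three actions form a nondegenerate triangle, with sides $f_1+f_2+f_3=0$. Both $\sum_i\ell(f_i)$ and $\sum_i\omega_{f_i}\ell(f_i)$ vanish, so the three sides have a common value $\omega$. Every other action forms a nondegenerate triangle with one of these sides, and the new sides have the same value. Hence $r=\omega\ell$ on all of $V$, and $\omega\ne0$ because an active pair exists. Each pair is therefore either active, with value $\omega$, or neither responsive nor influential. Now~\eqref{eq:weights} gives (i).

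Otherwise the points are collinear, so $\ell(f)=(a\T f)v$ for some $a\in\R^q$ and $v\ne0$. For $\lambda\perp v$, the function $f\mapsto\lambda\T r(f)$ is the inner product with a vector of $Z$. It vanishes on active pairs, and hence on $V$. Thus $r(f)=(b\T f)v$ for some $b$. Modulo constants, $Y$ is spanned by $a$ and $Z$ by $b$. Every matrix therefore satisfies $A\simeq c_A\,ab\T$, and $\omega_f=b\T f/a\T f$ on active pairs. Taking $e=f$ in~\eqref{eq:weights} gives $c_A=\sigma c_B$. Finally, rescaling and adding constants makes $a$ and $b$ rational, since $Y$ and $Z$ are spanned by rational vectors.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cases}]
The graph of arcs is strongly connected by Lemma~\ref{lem:active}. Fix an active pair $e_0$.

Suppose every closed walk has $\alpha(W)>0$. Then all walks from $e_0$ to a given $f$ have the same sign of $\alpha$, as one sees by appending a fixed return walk. Declare $f$ upward if this sign is positive. Exactly one of $f,-f$ is upward, and every arc between upward pairs has $\alpha>0$. So $\Gamma$ is ordered, a contradiction. Hence some closed walk has $\alpha(W)<0$.

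Assume that (A) fails. Every arc lies on a closed walk, so every arc has $\beta\ne0$ and can be reversed. In particular, $f\T Ae=0$ exactly when $e\T Bf=0$. Reversing a closed walk shows that $|\alpha(W)|=|\beta(W)|$. We can thus define $\omega_f=|\beta(W)/\alpha(W)|$ using any walk $W$ from $e_0$ to $f$. Every arc from $e$ to $f$ then has $\omega_f|\alpha|=\omega_e|\beta|$.

If $\alpha\beta$ has the same sign $\sigma$ on all arcs, then~\eqref{eq:weights} holds with positive weights. Lemma~\ref{lem:rigid} shows that $\Gamma$ is cooperative or competitive, after replacing $b$ by $-b$ if necessary. So both signs occur.

If (B) also fails, every closed walk has $\alpha(W)=\beta(W)$. Redefine $\omega_f=\beta(W)/\alpha(W)$, without the absolute value. Then~\eqref{eq:weights} holds with $\sigma=1$. The endpoints of an arc with $\alpha\beta<0$ have weights of opposite signs. This excludes case (i) of Lemma~\ref{lem:rigid}, and case (ii) gives (C).
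\end{proof}

\section{Hardness from one-way links}\label{sec:links}

\begin{proposition}\label{prop:links}
In cases (A) and (B), $\textsc{Nash}(\Gamma)$ is PPAD-hard for a fixed $\eps>0$ on graphs of bounded degree.
\end{proposition}

In each case we choose a sort $e_0$ and build the following gadget.

\begin{definition}
Let $u,v$ be distinct players of sort $e_0$. A \emph{link of sign $\sigma$} from $u$ to $v$ is a fixed network of new players, joined only to each other and to $u,v$, together with constants added to $g_u$ and $g_v$. For some $\eps>0$, whenever the new players satisfy~\eqref{eq:binary}, the link's total contribution to $g_v$ is within $1/50$ of $\sigma x_u$, and its contribution to $g_u$ is within $1/50$ of zero.
\end{definition}

\subsection{Amplification in series}

\begin{lemma}\label{lem:series}
In case (A), links of both signs exist.
\end{lemma}
\begin{proof}
Take $e_0$ on a closed walk $W_+$ with $|\alpha(W_+)|>|\beta(W_+)|$. There are closed walks at $e_0$ with either sign of $\alpha$: travel to a negative closed walk, traverse it zero times or once, and return. Put $N=50$. Appending a large even number of copies of $W_+$ gives a closed walk $W$ at $e_0$ with
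\[
 \operatorname{sign}\alpha(W)=\sigma,\qquad|\beta(W)/\alpha(W)|<N^{-2}.
\]
Let its arcs have coefficients $(\alpha_i,\beta_i)$ for $i=1,\dots,k$, where $k\ge3$. Negating intermediate sorts, we may assume that $\alpha_1,\dots,\alpha_{k-1}>0$. Then $\alpha_k$ has sign $\sigma$.

For a rational $\nu>0$, define positive weights backward along the walk:
\[
 w_k=\frac1{N|\alpha_k|},\qquad
 w_i=\frac{w_{i+1}|\beta_{i+1}|+\nu}{\alpha_i}\quad(1<i<k),\qquad
 w_1=\frac{N(w_2|\beta_2|+\nu)}{\alpha_1}.
\]
As $\nu\to0$, the number $w_1|\beta_1|$ tends to $|\beta(W)/\alpha(W)|$. Fix $\nu$ so that $w_1|\beta_1|<N^{-2}$.

For each $j\in[N]$, join $u$ to $v$ by a path of new players that follows $W$ with these weights. Write $y_1,\dots,y_{k-1}$ for their variables and put $y_k=x_v$. Choose constants so that their advantages are
\begin{align*}
 g_1&=w_1\alpha_1\Bigl(x_u-\frac{j-1/2}N\Bigr)+w_2\beta_2\bigl(y_2-\tfrac12\bigr),\\
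 g_i&=w_i\alpha_i\bigl(y_{i-1}-\tfrac12\bigr)+w_{i+1}\beta_{i+1}\bigl(y_{i+1}-\tfrac12\bigr)\qquad(1<i<k).
\end{align*}
Let $\eps<\nu/2$. If $x_u\ge j/N$, then $g_1\ge\nu/2$ whatever $y_2$ is, so $y_1=1$. Inductively $g_i\ge\nu/2$ and $y_i=1$ for all $i<k$. Likewise, all these variables are zero if $x_u\le(j-1)/N$.

The average of $y_{k-1}$ over the $N$ paths is therefore within $1/N$ of $x_u$. The paths add $\sigma$ times this average to $g_v$. They change $g_u$ by at most $Nw_1|\beta_1|<1/N$.
\end{proof}

\subsection{Cancellation in parallel}

Cancellation needs responses that are nearly linear. We get them from groups of players with staggered thresholds. A \emph{bank} with range $R$ and scale $\lambda$ consists of $N$ players of one sort who receive the same input $I\in[-R,R]$. The $j$th has advantage
\[
 \frac\lambda N\Bigl(I+R-\frac{(2j-1)R}N\Bigr).
\]
If $\eps<\lambda R/N^2$, she plays $1$ when $I+R\ge2jR/N$, and $0$ when $I+R\le2(j-1)R/N$. So the average $X$ of the bank satisfies
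\begin{equation}\label{eq:bank}
 \Bigl|X-\frac12-\frac I{2R}\Bigr|\le\frac1N.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $W$ be a closed walk at $e_0$ with $k\ge2$ arcs. There are rationals $c>0,d,d'$ with the following property. For all rational $\lambda>0$ and all $N$, some gadget between $u$ and $v$ contributes
\[
 \lambda\bigl(c\,\alpha(W)x_u+d\,x_v\bigr)\ \text{ to }g_v,
 \qquad
 \lambda\bigl(c\,\beta(W)x_v+d'x_u\bigr)\ \text{ to }g_u,
\]
up to an error $O(\lambda/N)$, once $\eps$ is small enough.
\end{lemma}
\begin{proof}
Let $R=2\max_i\{|\alpha_i|,|\beta_i|\}$. Use $u$ as layer $0$, $v$ as layer $k$, and a bank for each intermediate sort of $W$. Join consecutive layers completely, using the corresponding arc. The weight is $\lambda/N$ on edges incident to $u$ or $v$, and $\lambda/N^2$ otherwise. Write $X_i$ for the average of layer $i$. Bank $i$ has input $\alpha_iX_{i-1}+\beta_{i+1}X_{i+1}$, so
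\[
 X_i=\frac12+\frac{\alpha_iX_{i-1}+\beta_{i+1}X_{i+1}}{2R}+O(1/N)\qquad(0<i<k).
\]
The matrix of this system is the identity minus a tridiagonal matrix with absolute row sums at most $1/2$. It has determinant $D>0$ and an inverse of $\ell_\infty$ operator norm at most two. Hence each $X_i$ is within $O(1/N)$ of a fixed affine function of $x_u,x_v$.

Put $c=(2R)^{1-k}/D$. By Cramer's rule, the coefficient of $x_u$ in $X_{k-1}$ is $c\,\alpha_1\cdots\alpha_{k-1}$, and that of $x_v$ in $X_1$ is $c\,\beta_2\cdots\beta_k$. The gadget adds $\lambda\alpha_kX_{k-1}$ to $g_v$ and $\lambda\beta_1X_1$ to $g_u$. Private payoffs remove the constant terms.
\end{proof}

\begin{lemma}\label{lem:parallel}
In case (B), links of both signs exist.
\end{lemma}
\begin{proof}
Reversal preserves $\alpha\beta$, and the graph of arcs is connected. So some sort $e_0$ has outgoing arcs with both signs of $\alpha\beta$. Following one of them and then its reverse gives a closed walk $W_1$ at $e_0$ such that $\alpha(W_1)=\beta(W_1)$ has sign $\sigma$.

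Travel from $e_0$ to a closed walk of ratio $-1$, traverse it, and retrace the path. Reversing the result if necessary, we get a closed walk $W_2$ at $e_0$ such that $\alpha(W_2)=-\beta(W_2)$ has sign $\sigma$. We can make its length at least two by traversing it three times.

Apply Lemma~\ref{lem:linear} to both walks. Choose each scale so that the coefficient of $x_u$ in $g_v$ is $\sigma/2$. These contributions add to $\sigma x_u$. The coefficients of $x_v$ in $g_u$ are $\sigma/2$ and $-\sigma/2$, and they cancel.

What remains is a multiple of $x_v$ in $g_v$ and a multiple of $x_u$ in $g_u$. Attach a bank of range $R=|\alpha|$ to $v$ alone, using an arc $(\alpha,\beta)$ out of $e_0$ with weight $\lambda/N$. By~\eqref{eq:bank}, it adds $\lambda\alpha\beta x_v/(2R)$ to $g_v$, up to a constant and an error $O(\lambda/N)$. Both signs of $\alpha\beta$ are available, so we can cancel the unwanted term. Do the same at $u$. None of the scales depends on $N$, so a large $N$ makes both errors at most $1/50$.
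\end{proof}

\subsection{Completing the reduction}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
Given a circuit, create a player of sort $e_0$ for every node. Whenever $J_{vu}\ne0$, add a link of sign $J_{vu}$ from $u$ to $v$. Add the constant term of $F_v$ to $g_v$. Each node meets at most four links, so $|g_v-F_v(x)|\le4/50$. For a small constant $\eps\le1/50$, condition~\eqref{eq:binary} shows that $x$ is a $0$-solution.

The graph is simple and has bounded degree. All weights and private payoffs are bounded, so normalization changes $\eps$ by a constant factor. Lemma~\ref{lem:source} completes the proof.
\end{proof}

\section{Two-team languages and PCP for PPAD}\label{sec:team}

Let $1/\rho$ be a positive integer. In this section, a quantity is \emph{moderate} if it is at most $(2/\rho)^{O(1)}$. A rational is moderate if its numerator and denominator are.

\begin{proposition}\label{prop:team}
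Let $\Gamma$ be a two-team language. Given a circuit and $\rho$, one can construct, in time polynomial in $m$ and $1/\rho$, a normalized $\Gamma$-network of moderate degree and an accuracy $\eps$ with $1/\eps$ moderate. A $\rho$-solution can be computed in polynomial time from any $\eps$-equilibrium.
\end{proposition}

We pass through a min-max problem. Let $\Phi$ be a polynomial on a unit cube, with each variable designated a maximizer or a minimizer. The \emph{drift} of a maximizer is its partial derivative of $\Phi$, and the drift of a minimizer is the negative of that derivative. A point is \emph{$\eta$-stationary} if every variable with drift above $\eta$ equals $1$, and every variable with drift below $-\eta$ equals $0$.

\subsection{A sparse cubic min-max problem}

We may assume that $m$ is a square. Indeed, take $m$ disjoint copies of the circuit; a $\rho$-solution of the union restricts to a $\rho$-solution of some copy. Set
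\[
 \delta=\frac{\rho}{4\cdot10^5},\qquad N=\delta^{-3},\qquad K=5N\delta.
\]
The Margulis--Gabber--Galil graph on $m$ vertices is $8$-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$~\cite[Theorem~8.2]{hlw}. A power of its transition matrix gives a symmetric stochastic matrix $P$ with nontrivial eigenvalues at most $1/(20N^2)$ in absolute value. The entries of $P$ have a common moderate denominator. By Chebyshev's inequality, every $y\in[-N,N]^m$ with mean $\bar y$ satisfies
\begin{equation}\label{eq:sample}
 \#\bigl\{k:|(Py)_k-\bar y|>\tfrac1{20}\bigr\}\le m/N^2.
\end{equation}

For each node $v$, introduce a maximizing vector $s^v\in[0,1]^m$. For each $v$ and each integer $|i|\le N$, introduce a minimizing vector $x^{v,i}\in[0,1]^m$ and a maximizing vector $y^{v,i}\in[0,1]^m$. Write $d^{v,i}=y^{v,i}-x^{v,i}$, and for $k\in[m]$ define
\[
 E^v_k=\frac12\sum_i(d^{v,i}_k)^2,\qquad
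 H^v_k=\sum_iF_k(x^{v,i})\,d^{v,i}_k,\qquad
 G^v_k=F_v\Bigl(\frac{E^1_k}{20},\dots,\frac{E^m_k}{20}\Bigr).
\]
The objective is
\[
 \Phi=\sum_v\Bigl(\bigl\langle s^v,\ H^v+KPG^v\bigr\rangle+\frac\delta2\sum_i i\,\|d^{v,i}\|_2^2\Bigr).
\]
It has degree three and moderate coefficients, and each variable occurs in a moderate number of monomials. The blocks $(x^{v,i},y^{v,i})$ and the offsets $i\delta$ come from~\cite{bc}. The separate coordinates of $s^v$ and the matrix $P$ are what keep the problem sparse.

\begin{lemma}\label{lem:minmax}
At a $(\delta/2)$-stationary point, either some $y^{v,i}$ is a $\rho$-solution, or the vector $z$ with $z_v=\frac1{20m}\sum_kE^v_k$ is a $0$-solution.
\end{lemma}
\begin{proof}
Assume that no $y^{v,i}$ is a $\rho$-solution. Fix $v$ and omit it from superscripts. Put
\[
 \Delta=\frac K{20}\sum_wJ_{wv}Ps^w,\qquad\mu^i_k=i\delta+\Delta_k.
\]
Then $|\Delta_k|\le N\delta/2$. The drifts are
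\begin{align*}
 s_k:&\quad H_k+K(PG)_k,\\
 y^i_k:&\quad s_kF_k(x^i)+\mu^i_kd^i_k,\\
 x^i_k:&\quad s_kF_k(x^i)+\mu^i_kd^i_k-\sum_ls_lJ_{lk}d^i_l.
\end{align*}

\emph{Bounding the differences.}
Let $\hat s_k$ be the maximum of $s_k$ and of those $s_l$ with $J_{lk}\ne0$. The drifts of $x^i_k$ and $y^i_k$ differ by at most $2\hat s_k$. If $d^i_k>0$, then $y^i_k>0$ and $x^i_k<1$. The drift of $y^i_k$ is then at least $-\delta/2$, and that of $x^i_k$ is at most $\delta/2$. The case $d^i_k<0$ is symmetric. In either case the drift of $y^i_k$ has absolute value at most $2\hat s_k+\delta/2$. Since $|F_k|\le3/2$, we always have
\begin{equation}\label{eq:diff}
 |\mu^i_kd^i_k|\le4\hat s_k+\delta/2.
\end{equation}
For fixed $k$, the numbers $\mu^i_k$ form a progression with step $\delta$. For each integer $j\ge0$, at most two of them have absolute value in $[j\delta,(j+1)\delta)$, and none does if $j\ge2N$. Therefore
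\[
 |H_k|\le\frac32\Bigl(2+\frac{10}\delta\sum_{j=1}^{2N}\frac1j\Bigr)
 \le\frac{48\ln N}\delta<\frac K{20}-\frac\delta2.
\]
The last step uses $\ln N=3\ln(1/\delta)$, $K/20=1/(4\delta^2)$ and $1/\delta\ge4\cdot10^5$. It follows that $s_k=1$ if $(PG)_k>1/20$, and $s_k=0$ if $(PG)_k<-1/20$. The entries of $G$ lie in $[-N,N]$ and have mean $F_v(z)$, so~\eqref{eq:sample} applies to $G$.

\emph{The case $F_v(z)<-1/10$.}
Here $s_k=0$ for all but $m/N^2$ coordinates. Hence $\hat s_k=0$ for all but $3m/N^2$. At these coordinates,~\eqref{eq:diff} gives
\[
 E_k\le\frac12\Bigl(2+2\sum_{j\ge1}\frac1{4j^2}\Bigr)<\frac32.
\]
Every coordinate has $E_k\le N+1$. The mean of $E$ is thus at most $2$, and $z_v\le1/10$.

\emph{The case $F_v(z)>1/10$.}
Let $\bar\Delta$ be the mean of $\Delta$. Call $k$ \emph{good} if $s_k=1$ and $|\Delta_k-\bar\Delta|\le1/20$. Applying~\eqref{eq:sample} twice shows that at most $2m/N^2\le\rho m/2$ coordinates are not good.

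At least $1/\delta$ indices $i$ satisfy $|i\delta+\bar\Delta|\le1/2$. Fix one, and let $k$ be good, so that $|\mu^i_k|\le1$. Suppose that $|d^i_l|\le1/40$ for $l=k$ and for every $l$ with $J_{kl}\ne0$. Then the drift of $y^i_k$ is within $3/40$ of $F_k(y^i)$. Since $\delta/2\le1/40$, stationarity shows that $y^i$ satisfies node $k$.

By assumption, $y^i$ fails at more than $\rho m/2$ good nodes. Each coordinate with $|d^i_l|>1/40$ accounts for at most three of them, so there are at least $\rho m/6$ such coordinates. Summing over the chosen indices,
\[
 \frac1m\sum_kE_k\ge\frac12\cdot\frac1\delta\cdot\frac\rho6\cdot\frac1{1600}>20.
\]
Thus $z_v>1$, and $z$ satisfies $v$ in both cases.
\end{proof}

\subsection{From the cubic problem to a network}

\begin{proof}[Proof of Proposition~\ref{prop:team}]
Take a game of $\Gamma$ with $c\ne0$, and absorb $c$ into $a$. Choose pairs $e_+,e_-$ with $b\T e_\pm>0$ and $a\T e_+>0>a\T e_-$. Give each player $v$ a team $\tau_v=\pm1$ and the corresponding sort $e_v$. For any desired $Q_{uv}>0$, use this game on the edge $uv$ with weight $Q_{uv}/((b\T e_u)(b\T e_v))$. Up to a fixed positive factor for each team, the advantages become
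\begin{equation}\label{eq:team}
 g_v=\tau_v\Bigl(\text{constant}+\sum_uQ_{uv}x_u\Bigr).
\end{equation}
These factors change the accuracy by only a constant, so we ignore them.

Create a \emph{main player} for each variable of $\Phi$, on team $+1$ for a maximizer and $-1$ for a minimizer. Apply the identities
\begin{align*}
 2xy&=(x+y)^2-x^2-y^2,\\
 6xyz&=(x+y+z)^3-(x+y)^3-(x+z)^3-(y+z)^3+x^3+y^3+z^3
\end{align*}
to each monomial. This writes $\Phi$ as an affine function plus terms $\psi(I)$. In each term, $\psi(I)$ is $\kappa I^2$ or $\kappa I^3$ with a moderate $\kappa\ne0$. The argument $I=\sum_vc_vx_v\in[0,3]$ is a sum of at most three variables, with repetitions allowed. Each variable occurs in a moderate number of terms. Private payoffs supply the gradient of the affine part.

For each term, put $t_j=3j/M$ and $D_j=\psi'(t_j)-\psi'(t_{j-1})$ for $j\in[M]$. Every $D_j$ has the sign of $\kappa$, and $|\kappa|/M^2\le|D_j|=O(|\kappa|/M)$. Add $M$ players on team $\operatorname{sign}\kappa$. Join the $j$th to each main player $v$ occurring in $I$, with $Q=|D_j|c_v$. Choose her constant so that her advantage is
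\[
 D_j\Bigl(I-\frac{t_{j-1}+t_j}2\Bigr).
\]
Let $\eps<|\kappa|/M^3$. If $\kappa>0$, she plays $1$ when $I\ge t_j$ and $0$ when $I\le t_{j-1}$. If $\kappa<0$, she does the opposite. In both cases the sum telescopes. Inside the parentheses of~\eqref{eq:team}, the new players add
\[
 c_v\psi'(I)+\text{constant}+O(|\kappa|/M)
\]
for each main player $v$. The first term is the partial derivative of $\psi(I)$ in $x_v$, and we cancel the constant.

A moderate $M$ makes every main player's advantage differ from her drift by at most $\delta/4$. Choose $\eps\le\delta/4$ below all the bounds $|\kappa|/M^3$, with $1/\eps$ moderate. The main players of an $\eps$-equilibrium then form a $(\delta/2)$-stationary point. Lemma~\ref{lem:minmax} gives polynomially many candidates, one of which is a $\rho$-solution, and we test each. The graph is simple, and its degree and normalizing factor are moderate.
\end{proof}

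\begin{proof}[Proof of Theorem~\ref{thm:main}(3) and Theorem~\ref{thm:constant}]
Apply Proposition~\ref{prop:cases}. Proposition~\ref{prop:links} covers cases (A) and (B). In case (C), use Proposition~\ref{prop:team} with $\rho=1/(m+1)$. A $\rho$-solution is then a $0$-solution and $1/\eps$ is polynomial, which proves hardness unconditionally. Under PCP for PPAD, use instead a constant $\rho$ from Lemma~\ref{lem:source}. The degree and the accuracy are then constant.
\end{proof}

\section{The tractable languages}\label{sec:alg}

The three lemmas of this section prove parts (1) and (2) of Theorem~\ref{thm:main}. Let $n$ be the number of players.

\begin{lemma}
If $\Gamma$ is ordered, a pure equilibrium can be found in polynomial time.
\end{lemma}
\begin{proof}
Let $h=\sum A\T f$, summed over the matrices $A$ of $\Gamma$ and the upward pairs $f$. Call $h_s$ the \emph{height} of action $s$. For an upward pair $e$, all terms of $h\T e$ are nonnegative, and one is positive by Lemma~\ref{lem:active}. For a pair that is not influential, $h\T e=0$.

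If two actions form a pair that is not responsive, their payoff difference does not depend on the profile. Each player keeps only a best action from each such class. Any two of her remaining actions either form an active pair, directed upward by height, or have equal height and affect no neighbor's payoff differences. Raising the heights of her neighbors therefore weakly increases her gain from a higher action over a lower one. So the least height of her best responses is nondecreasing in their heights.

Start every player at her least height. In each round, all players move to a best response of least height. Heights never decrease, so within $nq$ rounds some round leaves them unchanged. That round changes no payoff differences, and its resulting profile is an equilibrium.
\end{proof}

\begin{lemma}\label{lem:exactform}
Suppose every edge satisfies $A_{uv}\simeq\sigma A_{vu}\T$. If $\sigma=-1$, an exact equilibrium can be found in polynomial time. If $\sigma=1$, a pure $\eps$-equilibrium can be found with $O(n/\eps)$ best-response moves. The private payoffs need not be bounded.
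\end{lemma}
\begin{proof}
We may assume $A_{uv}=\sigma A_{vu}\T$. For $\sigma=-1$, minimize $\sum_v(t_v-\theta_v\T p_v)$ over profiles $p$ and numbers $t_v$ with $t_v\one\ge\pi_v(p)$. This is a linear program. The edge payoffs sum to zero, so its objective equals $\sum_v(t_v-p_v\T\pi_v(p))$. This is nonnegative, and by Nash's theorem its minimum is zero. Every optimum is thus an equilibrium.

For $\sigma=1$, the function $\sum_v\theta_v(s_v)+\sum_{uv}w_{uv}A_{uv}(s_u,s_v)$ is an exact potential. Start each player at an action of largest private payoff. From there the potential can rise by only $O(n)$. Make any move that gains more than $\eps$ until none remains.
\end{proof}

\begin{lemma}
The conclusions of Lemma~\ref{lem:exactform} also hold under condition (ii) of Definition~\ref{def:classes}.
\end{lemma}
\begin{proof}
We may assume $A_{vu}=c_{vu}ab\T$ with $c_{vu}=\sigma c_{uv}$. Action $s$ of player $v$ then pays $a_sI_v+\theta_v(s)$, where $I_v=\sum_uw_{uv}c_{vu}b\T p_u$.

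Consider the upper envelope of the lines $I\mapsto a_sI+\theta_v(s)$, and keep one action for each of its pieces. From left to right, $a_s$ strictly increases. By comonotonicity, $b_s$ does not decrease. Let $y_1<\dots<y_r$ be the values of $b_s$ that occur. The pieces with value $y_j$ cover a closed interval $T_j$. Let $t_j$ be the common endpoint of $T_j$ and $T_{j+1}$.

Define an auxiliary game in which $v$ has actions $y_1,\dots,y_r$. Her private payoffs are given by $\theta'_1=0$ and $\theta'_{j+1}=\theta'_j-(y_{j+1}-y_j)t_j$. On the edge $uv$, choosing $y$ against $y'$ pays her $w_{uv}c_{vu}yy'$. Thus $y_j$ pays $y_jI_v+\theta'_j$ in total, and is a best response exactly when $I_v\in T_j$. The algorithms of Lemma~\ref{lem:exactform} apply to this game.

In the resulting profile, replace each $y_j$ by a best original action among those with $b_s=y_j$. This leaves every $I_v$ unchanged. Let $\gamma$ be the smallest positive gap between entries of $b$. If $y_j$ is within $\eps'$ of a best response, then $I_v$ is within $\eps'/\gamma$ of $T_j$. Its replacement is then within $2\|a\|_\infty\eps'/\gamma$ of a best response. Take $\eps'=0$ when $\sigma=-1$, and a small multiple of $\eps$ when $\sigma=1$.
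\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For $q=2$, the three listed conditions are the cooperative, competitive and ordered cases. The only pairs are $\pm e$, so there are no two-team languages.

Rock--paper--scissors is zero-sum when $w=l$. In general, let action $s+1$ beat action $s$ modulo three, and put $e_s=\one_s-\one_{s+1}$. The arc from $e_s$ to $e_{s+1}$ has $\alpha=2w+l$ and $\beta=-(w+2l)$. Following it and returning gives a closed walk with $\alpha(W)<0$. If $w\ne l$, one orientation of the triangle $e_1e_2e_3$ has $|\alpha(W)|>|\beta(W)|$. Proposition~\ref{prop:links} applies.
\end{proof}

\section{Discussion}

Unless $\mathrm{PPAD}\subseteq\mathrm P$, a prescribed set of interactions admits a fully polynomial approximation scheme only because of a potential, a minimax theorem, or monotone best responses. Our arguments do not settle three finer questions.

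\paragraph{Exact equilibria of cooperative languages.}
These languages admit an approximation scheme, but we do not determine the complexity of their exact equilibria. That question includes mixed equilibria of network coordination games, considered in~\cite{cd}.

\paragraph{Two teams without a PCP.}
Lemma~\ref{lem:minmax} needs an inner instance that stays hard when a constant fraction of its nodes may fail. Is PCP for PPAD necessary for constant-error hardness of two-team languages on bounded-degree graphs?

\paragraph{Players of different kinds.}
Lemma~\ref{lem:active} uses the fact that every player may take either role in every game. If players have types and each game is restricted to certain types, the graph of arcs need not be strongly connected. New tractable cases then appear, such as networks with acyclic influence. A classification in that setting would have to account for combinations of the three cases above.

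\end{document}
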